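\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cone}{\mathfrak{c}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\Hm}{\mathcal{H}^1}

\begin{document}

\title{Entropy Characterization of Positive Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple Lie group with a $\Theta$-positive structure and let $\Gamma\subset G$ be a finitely presented, one-ended, Zariski dense subgroup. We show that the critical exponents of the roots in $\Theta$ are at least one, and that they all equal one exactly when $\Gamma$ is virtually a closed surface group and is $\Theta$-positive. No hyperbolicity, boundary map or Anosov condition is assumed. The main step holds in every semisimple group: if one simple root has exponent one, then $\Gamma$ is virtually a surface group and is Anosov for that root. As an application, we characterize Hitchin representations among all completely reducible representations into $\mathrm{PSL}(d,\C)$.
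\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented hyperbolic surface. The Poincar\'e series of its holonomy has critical exponent one, whichever hyperbolic structure is chosen. Bowen~\cite{Bowen} proved that this value recognizes Fuchsian groups: every other quasi-Fuchsian representation has a larger exponent. Later work, notably of Sullivan~\cite{Sullivan} and Bishop--Jones~\cite{BJ}, removed the quasi-Fuchsian hypothesis. Thus a single number picks out Teichm\"uller space among all representations of $\pi_1(S)$ into $\mathrm{PSL}(2,\C)$.

In higher rank there is one critical exponent for each simple root. Potrie--Sambarino~\cite{PS} discovered that all of them equal one for a Hitchin representation. Pozzetti--Sambarino--Wienhard~\cite{PSW2} proved the same for the long root of a maximal representation, and Yao~\cite{Y1} proved it for all the $\Theta$-positive representations of Guichard--Wienhard~\cite{GW} and all roots in $\Theta$. This identity is the source of the entropy bounds in \cite{PS}, and of Yao's rigidity theorem for maximal representations \cite{Y2}.

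The goal of this paper is the converse. We show that the identity characterizes positivity, with no dynamical assumption on the representation. It even forces the group to be a surface group.

\subsection{Positive representations}
Throughout, $G$ is the identity component of the real points of a connected semisimple algebraic group. Let $\Delta$ be its set of simple restricted roots and $\kappa$ its Cartan projection. For a subgroup $\Gamma\subset G$ and $\alpha\in\Delta$, the \emph{critical exponent} is
\[
\delta_\Gamma(\alpha)=\inf\Big\{s>0 \;\Big|\; \sum_{\gamma\in\Gamma}e^{-s\alpha(\kappa(\gamma))}<\infty\Big\}\in[0,\infty].
\]
Suppose that $G$ has a $\Theta$-positive structure, where $\emptyset\ne\Theta\subset\Delta$ (see Section~\ref{sec:pos}). We call $\Gamma$ \emph{$\Theta$-positive} if it is virtually a closed surface group and there is a continuous, equivariant, positive map from the circle $\partial\Gamma$ to the flag manifold $\mathcal F_\Theta$.

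\begin{theorem}\label{main}
Suppose that $G$ has a $\Theta$-positive structure, and let $\Gamma\subset G$ be finitely presented, one-ended and Zariski dense. Then $\delta_\Gamma(\alpha)\ge1$ for every $\alpha\in\Theta$. Equality holds for all $\alpha\in\Theta$ if and only if $\Gamma$ is $\Theta$-positive.
\end{theorem}

For a representation $\rho:\pi_1(S)\to G$, define $\delta_\rho(\alpha)$ by summing over $\pi_1(S)$. If it is finite, then $\rho$ has finite kernel and so is injective. In $\mathrm{Sp}(2n,\R)$, positivity for the long root is equivalent to maximality of the absolute value of the Toledo invariant \cite[Theorem~8]{BIW}. Writing $\sigma_1\ge\sigma_2\ge\cdots$ for singular values, we obtain the following.

\begin{corollary}
A Zariski dense representation $\rho:\pi_1(S)\to G$ is $\Theta$-positive if and only if $\delta_\rho(\alpha)\le1$ for all $\alpha\in\Theta$. In particular, a Zariski dense $\rho:\pi_1(S)\to\mathrm{Sp}(2n,\R)$ is maximal if and only if
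\[
\sum_{\gamma\in\pi_1(S)}\sigma_n(\rho(\gamma))^{-2s}<\infty\qquad\text{for all } s>1.
\]
\end{corollary}

Zariski density cannot be dropped. The direct sum of a Fuchsian representation and its orientation-reversed copy is a representation into $\mathrm{Sp}(4,\R)$ with exponent one and Toledo invariant zero.

\subsection{Hitchin representations}
When all the simple roots are used, complete reducibility is enough. Let $\alpha_1,\dots,\alpha_{d-1}$ be the simple roots of $\mathrm{PSL}(d,\C)$, so that $\alpha_k(\kappa(g))=\log(\sigma_k(g)/\sigma_{k+1}(g))$.

\begin{theorem}\label{hitchin}
Let $\Gamma\subset\mathrm{PSL}(d,\C)$ be finitely presented, one-ended and completely reducible. Then $\delta_\Gamma(\alpha_k)\le1$ for all $k$ if and only if $\Gamma$ is virtually a closed surface group and, after conjugation, lies in $\mathrm{PGL}(d,\R)$ and has a continuous equivariant positive map from $\partial\Gamma$ to the real flag manifold.

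In particular, a completely reducible $\rho:\pi_1(S)\to\mathrm{PSL}(d,\C)$ is conjugate to a Hitchin representation if and only if
\[
\sum_{\gamma\in\pi_1(S)}\Big(\frac{\sigma_{k+1}(\rho(\gamma))}{\sigma_k(\rho(\gamma))}\Big)^{s}<\infty\qquad\text{for all } s>1 \text{ and } 1\le k<d.
\]
\end{theorem}

The second statement follows from the first because Hitchin representations are exactly the positive ones \cite[Theorem~1.15]{FG}. The first statement fails without complete reducibility: a rank two parabolic subgroup of $\mathrm{PSL}(2,\C)$ has exponent one.

\subsection{A single root}
Both theorems rest on the next one, in which $G$ need not have a positive structure. Let $\g_\alpha$ denote the root space of $\alpha$.

\begin{theorem}\label{single}
Let $\Gamma\subset G$ be finitely presented, one-ended and Zariski dense, and let $\alpha\in\Delta$. Then $\delta_\Gamma(\alpha)\ge1$. Equality holds if and only if $\Gamma$ is virtually a closed surface group, $\Gamma$ is $\alpha$-Anosov, and its limit set in $\mathcal F_{\{\alpha\}}$ is a rectifiable Jordan curve. In that case $\dim\g_\alpha=1$.
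\end{theorem}

So the inequality is always strict when $G$ is a complex group, regarded as a real one. In rank one we get a form of Bowen's theorem in which geometric finiteness is not assumed.

\begin{corollary}
Let $\Gamma\subset\mathrm{Isom}(\mathbb H^n)$ be discrete, non-elementary, finitely presented and one-ended. If its critical exponent is at most one, then it acts cocompactly on a totally geodesic plane.
\end{corollary}

\begin{proof}
Let $\mathbb H^m$, $m\ge2$, be the smallest invariant totally geodesic subspace. The action on it has finite kernel, and a finite index subgroup of the image is Zariski dense in $\mathrm{SO}^\circ(m,1)$ (see \cite{CG}). There $\dim\g_\alpha=m-1$, so $m=2$. A finitely generated one-ended discrete group of isometries of $\mathbb H^2$ is cocompact.
\end{proof}

\subsection{Historical comments}
The fact that positivity implies exponent one is due to the authors cited above, and \cite{PSW2} already deduces exponent one from a Lipschitz limit curve. The opposite implications are the new part of our theorems. For Anosov subgroups, the inequality $\delta_\Gamma(\alpha)\ge1$ follows from the Hausdorff dimension bound of Glorieux--Monclair--Tholozan~\cite{GMT} and Pozzetti--Sambarino--Wienhard~\cite{PSW1}. For geometrically finite Kleinian groups in any dimension, see Kapovich~\cite{Kap}.

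The partial converses in higher rank that we know of all start from an Anosov representation. Farre--Pozzetti--Viaggi~\cite[Theorem~A]{FPV} showed that a fully hyperconvex representation into $\mathrm{PSL}(d,\C)$ has a limit set of Hausdorff dimension one exactly when it is conjugate into $\mathrm{PSL}(d,\R)$. Yao~\cite{Y3} characterized Hitchin representations by Hausdorff dimension one among irreducible Anosov surface group representations in dimension three. Davalo~\cite{Davalo} showed that an $\{n-1,n\}$-Anosov representation into $\mathrm{Sp}(2n,\R)$ is maximal exactly when it has the hyperconvexity property $H_n$.

Our starting point is the measurable hypertransversality of \cite[Section~3]{Y2}. It says that a maximal limit curve projects injectively to a projective line along the annihilator of any of its tangent lines. We run this backwards: we construct such a projection from the exponent, and deduce the Anosov property and positivity from it.

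Several tools are borrowed. Lemma~\ref{packing} adapts the generic products of Abels--Margulis--Soifer~\cite{AMS} and Quint~\cite{Quint}. The parity argument in Lemma~\ref{cut} is Tim\'ar's proof \cite{Timar} of a theorem of Babson--Benjamini~\cite{BB}. Rescaling a limit set at a density point is classical, and is used for Anosov curves in \cite{Y3}. Bounding a root from below by the cross-ratio of a projection is the idea behind the collar lemma of \cite{BGLPW}.

We do not treat surfaces with cusps, and we do not know whether finite presentation can be weakened to finite generation.

\subsection{Outline of the paper}
Section~\ref{sec2} fixes notation. In Section~\ref{sec3} we show that exponent one forces the limit set to be a continuum of finite length. We do this by mapping cut sets of the Cayley graph to the flag manifold.

In Section~\ref{sec4} we rescale this continuum by elements of $\Gamma$ at a point where it has a tangent. This shows that it is a circle, that $\Gamma$ is virtually a surface group, and that some linear projection of the circle preserves the cyclic order.

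In Section~\ref{sec5} we show that such projections satisfy a uniform H\"older estimate, which gives the Anosov property and Theorem~\ref{single}. In Section~\ref{sec6} we show that the velocity of the limit curve stays in the cones defining the positive structure, and we prove Theorems~\ref{main} and~\ref{hitchin}.

\section{Notation and preliminaries}\label{sec2}

\subsection{Basics of $G$}
Fix a maximal compact subgroup $K$ and a Cartan subspace $\mathfrak a$ with a positive chamber. Let $M$ be the centralizer of $\mathfrak a$ in $K$. For each $g\in G$ fix a decomposition $g=k_g\exp(\kappa(g))\,l_g$ with $k_g,l_g\in K$. For $\Theta\subset\Delta$, let $\mathsf P_\Theta$ and $\mathsf P_\Theta^{\mathrm{opp}}$ be the standard opposite parabolic subgroups, with $\mathsf P_\Delta$ minimal. Put $\mathsf L_\Theta=\mathsf P_\Theta\cap\mathsf P_\Theta^{\mathrm{opp}}$ and $\mathcal F_\Theta=G/\mathsf P_\Theta$. We have $\mathsf L_\Theta=M\mathsf L_\Theta^\circ$.

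Since $G$ is Zariski connected, a finite intersection of nonempty Zariski open subsets meets every Zariski dense subset. Passing to a finite index subgroup of $\Gamma$ preserves our hypotheses and the critical exponents.

\subsection{The Tits representation}
Fix $\alpha\in\Delta$. There is an irreducible real representation $V=V_\alpha$ of $G$ with the following properties (see \cite[Chapter~6]{BQ}). Its highest weight space is a line $\R v_0$ with stabilizer $\mathsf P_{\{\alpha\}}$. If $\omega$ is the highest weight, all other weights have the form $\omega-\alpha-\sum_{\beta\in\Delta}n_\beta\beta$ with $n_\beta\ge0$. The map $Y\mapsto v_0\wedge Yv_0$ is injective on the sum of the negative root spaces whose roots involve $\alpha$, and vanishes on the other negative root spaces. We choose a $K$-invariant inner product for which $\mathfrak a$ is self-adjoint and $\|v_0\|=1$. Then
\[
c(g):=e^{-\alpha(\kappa(g))}=\frac{\sigma_2(g)}{\sigma_1(g)}=\frac{\|\wedge^2g\|}{\|g\|^2},
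\]
where norms and singular values refer to the action on $V$.

For $q\in\PP(V)$, let $\hat q$ be a unit vector in $q$, and put $d(q,q')=\|\hat q\wedge\hat q'\|$. Define
\[
v_g=k_gv_0,\qquad p_g=[v_g]\in\PP(V),\qquad \psi_g=\langle l_g\,\cdot\,,v_0\rangle\in V^*.
\]
Then
\begin{equation}\label{rankone}
g=\|g\|\,(v_g\otimes\psi_g+R_g),\qquad \|R_g\|=c(g),\qquad R_g(V)\perp v_g,
\end{equation}
and therefore
\begin{equation}\label{attract}
d(gq,p_g)\le \frac{c(g)}{|\psi_g(\hat q)|}.
\end{equation}
For each $h\in G$ there is a constant $C_h$ such that, for all $g\in G$,
\begin{equation}\label{neighbour}
c(gh),\ c(hg),\ d(p_{gh},p_g),\ d(p_{hg},hp_g)\ \le\ C_h\,c(g)
\end{equation}
(see \cite[Appendix~A]{BPS}).

Put $\bar g=\wedge^2g/\|\wedge^2g\|$, and let $\mathcal K$ be the closure of $\{\bar g\mid g\in G\}$. The subspace $v_0\wedge\g_{-\alpha}v_0$ has weight $2\omega-\alpha$. So if $\bar g_n\to B$, $k_{g_n}\to k$ and $l_{g_n}\to l$, then
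\begin{equation}\label{KAL}
B=kAl,\quad\text{where $A$ is self-adjoint and fixes $v_0\wedge\g_{-\alpha}v_0$ pointwise.}
\end{equation}
Fix a unit vector $\e=v_0\wedge Y_\alpha v_0$ with $Y_\alpha\in\g_{-\alpha}$, and put $\e^*=\langle\,\cdot\,,\e\rangle$. The description of the weights shows that $\e$ is fixed by the positive root subgroups. Dually, $\e^*$ is fixed by the negative ones.

\subsection{Limit sets}
Let $\Gamma\subset G$ be Zariski dense with $\delta_\Gamma(\alpha)<\infty$. Then $c(\gamma)\to0$ as $\gamma$ leaves every finite subset of $\Gamma$. The \emph{limit set} $\Lambda=\Lambda_\alpha$ is the set of limits of $p_{\gamma_n}$ along sequences of distinct elements. It is a compact subset of $G[v_0]\cong\mathcal F_{\{\alpha\}}$. By \eqref{neighbour}, it is $\Gamma$-invariant and is the same for all finite index subgroups.

\begin{lemma}\label{limitset}
\leavevmode
\begin{enumerate}
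\item If $\Gamma$ acts minimally on a compact space $Z$, if $z\in Z$, and if $O\subset Z$ is open and nonempty, then $\{\gamma\mid\gamma z\in O\}$ is Zariski dense.
\item The action on $\Lambda$ is minimal, and every nonempty open subset of $\Lambda$ spans $V$.
\item There is an element $\gamma_0\in\Gamma$ of infinite order such that $p_{\gamma_0^n}$ converges.
\end{enumerate}
\end{lemma}

\begin{proof}
Finitely many translates of $O$ cover $Z$, so finitely many translates of the set in (1) cover $\Gamma$. This proves (1).

Let $p\in\Lambda$. Choose distinct $\gamma_n$ with $v_{\gamma_n}\to\hat p$ and $\psi_{\gamma_n}\to\psi$. For any $q\in\PP(V)$, irreducibility gives $h\in\Gamma$ with $\psi(h\hat q)\ne0$, and then $\gamma_nhq\to p$. So the action is minimal, and the rest of (2) follows from (1) and irreducibility.

Now take $q=p$. Then $\gamma_nh/\|\gamma_n\|$ converges to a rank one map which is not nilpotent. So $\gamma_0=\gamma_nh$ is proximal for large $n$, and $p_{\gamma_0^m}$ converges to its attracting line as $m\to\infty$.
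\end{proof}

\subsection{Anosov subgroups}\label{sec:anosov}
A finitely generated subgroup $\Gamma$ is \emph{$\Theta$-Anosov} if there are $\theta,C>0$ with $\alpha(\kappa(\gamma))\ge\theta|\gamma|-C$ for all $\gamma\in\Gamma$ and $\alpha\in\Theta$. Here $|\gamma|$ is the word length. Adding the opposite roots to $\Theta$ does not change this condition, so assume that $\Theta$ is invariant under the opposition involution.

Let $F_0,F_\infty\in\mathcal F_\Theta$ be the flags fixed by $\mathsf P_\Theta$ and $\mathsf P_\Theta^{\mathrm{opp}}$. Let $\U$ be the unipotent radical of $\mathsf P_\Theta^{\mathrm{opp}}$. The map $u\mapsto uF_0$ is a diffeomorphism from $\U$ onto the set of flags transverse to $F_\infty$.

A $\Theta$-Anosov subgroup is word hyperbolic and has a continuous equivariant \emph{limit map} $\xi:\partial\Gamma\to\mathcal F_\Theta$, which sends distinct points to transverse flags \cite{KLP,GGKW,BPS}. If $\gamma_n\to x$, $\gamma_n^{-1}\to y$, $k_{\gamma_n}\to k$ and $l_{\gamma_n}\to l$, then
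\begin{equation}\label{cartan}
\xi(x)=kF_0,\qquad \xi(y)=l^{-1}F_\infty.
\end{equation}
In particular, for $\alpha\in\Theta$ the map $\xi$ induces a homeomorphism $\xi_\alpha:\partial\Gamma\to\Lambda_\alpha$.

\subsection{Positivity in $\mathcal F_\Theta$}\label{sec:pos}
For $\alpha\in\Theta$, let $\mathfrak u_{-\alpha}$ be the sum of the $\g_{-\beta}$ with $\beta-\alpha\in\mathrm{Span}(\Delta\setminus\Theta)$. Following \cite{GW}, $G$ has a \emph{$\Theta$-positive structure} if each $\mathfrak u_{-\alpha}$ contains an $\mathsf L_\Theta^\circ$-invariant closed convex cone $\cone_\alpha$ which has nonempty interior and contains no line. Each cone is then unique up to sign, and $\Theta$ is invariant under the opposition involution.

For a choice of the cones, let $\U^{\ge0}$ be the semigroup generated by the sets $\exp(\cone_\alpha)$, and let $\U^{>0}$ be its interior in $\U$. By \cite[Theorems~1.3 and~1.4]{GW}, $\U^{\ge0}$ is the closure of $\U^{>0}$, and $\U^{>0}$ is a connected component of the set of $u$ with $uF_0$ transverse to $F_0$. Hence
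\begin{equation}\label{strict}
\U^{>0}=\{u\in\U^{\ge0}\mid uF_0\text{ is transverse to }F_0\}.
\end{equation}
A tuple of flags is \emph{positive} if, for some choice of the cones, it equals
\[
g\,(F_0,\ u_1F_0,\ u_1u_2F_0,\ \dots,\ u_1\cdots u_mF_0,\ F_\infty),\qquad g\in G,\quad u_i\in\U^{>0}.
\]
Positivity passes to subtuples and is invariant under dihedral permutations \cite[Section~13]{GW}. A map from a circle to $\mathcal F_\Theta$ is \emph{positive} if it sends cyclically ordered tuples to positive tuples.

\begin{lemma}\label{integrate}
Let $u:[a,b]\to\U$ be Lipschitz, with $u^{-1}\dot u\in\bigoplus_{\alpha\in\Theta}\cone_\alpha$ almost everywhere. Then $u(a)^{-1}u(b)\in\U^{\ge0}$.
\end{lemma}

\begin{proof}
Since $\U^{\ge0}$ is a closed semigroup, the Trotter formula shows that it contains $\exp(\bigoplus\cone_\alpha)$. This proves the lemma when $u^{-1}\dot u$ is a step function. In general, approximate $u^{-1}\dot u$ in $L^1$ by its averages over fine partitions. These take values in the same convex cone, and the corresponding solutions converge to $u$ by Gronwall's inequality.
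\end{proof}

\section{The Length of the Limit Set}\label{sec3}

In this section and the next, $\Gamma\subset G$ is finitely presented, one-ended and Zariski dense. We fix $\alpha\in\Delta$ and assume that $\delta:=\delta_\Gamma(\alpha)$ is finite.

\subsection{A packing lemma}
The definition of $\delta$ bounds the number of $\gamma$ with $c(\gamma)\ge r$ by $r^{-\delta-o(1)}$. We need a bound without the error term.

\begin{lemma}\label{packing}
For each $L\ge1$ there is $C>0$ such that the following holds for all small $r>0$. If $Q\subset\Gamma$ satisfies $r\le c(\gamma)\le Lr$ for all $\gamma\in Q$, and the points $p_\gamma$, $\gamma\in Q$, are pairwise at distance at least $r$, then $\#Q\le Cr^{-\delta}$.
\end{lemma}

\begin{proof}
Let $v\in V$ and $\psi\in V^*$ be unit vectors, and let $B',B\in\mathcal K$. Each of the conditions
\[
\psi(hv)\ne0,\qquad B'(\wedge^2h)B\ne0
\]
defines a nonempty Zariski open set of elements $h\in G$. For the second one, write $B'=k'A'l'$ and $B=kAl$ as in \eqref{KAL}, and take $h=(l')^{-1}k^{-1}$. By Zariski density and compactness, there are a finite set $E\subset\Gamma$ and $\epsilon>0$ such that, for all $(v,\psi,B',B)$, some $h\in E$ satisfies
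\begin{equation}\label{generic}
|\psi(hv)|\ge2\epsilon\|hv\|,\qquad \|B'(\wedge^2h)B\|\ge2\epsilon.
\end{equation}
Choose $\epsilon'\in(0,\epsilon/2)$ so small that these inequalities persist, with $\epsilon$ in place of $2\epsilon$, when $[v]$ and $B$ are moved by at most $2\epsilon'$.

By the pigeonhole principle there is $Q'\subset Q$ with $\#Q\le C_1\#Q'$, where $C_1$ is independent of $r$ and $Q$, such that:
\begin{itemize}
\item for $\gamma\in Q'$, each entry of $(v_\gamma,\psi_\gamma,\bar\gamma)$ is within $\epsilon'$ of the corresponding entry of one fixed triple $(v,\psi,B)$;
\item the points $p_\gamma$, $\gamma\in Q'$, are pairwise at distance at least $5Lr/\epsilon$.
\end{itemize}
Let $D=\{q\in\PP(V)\mid|\psi(\hat q)|\ge\epsilon\}$. By \eqref{attract}, for $\gamma\in Q'$ the set $\gamma D$ lies within $2Lr/\epsilon$ of $p_\gamma$. So these sets are pairwise disjoint, and for small $r$ they lie within $2\epsilon'$ of $[v]$.

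For $w\in\Gamma$, choose $h_w\in E$ satisfying \eqref{generic} with $B'=\bar w$. Call the elements $wh_w\gamma$, $\gamma\in Q'$, the children of $w$. By the first inequality, the sets $wh_w\gamma D$ are pairwise disjoint subsets of $wD$. By the second,
\[
c(wh_w\gamma)\ge\frac{\epsilon\,\|\wedge^2w\|\,\|\wedge^2\gamma\|}{\|w\|^2\|h_w\|^2\|\gamma\|^2}\ge\epsilon_1r\,c(w),\qquad \epsilon_1:=\frac{\epsilon}{\max_{h\in E}\|h\|^2}.
\]
Starting from the identity, the $n$-th generation therefore consists of $(\#Q')^n$ distinct elements, each with $c\ge(\epsilon_1r)^n$. The series $\sum_\Gamma c(\gamma)^s$ converges for $s>\delta$, so $\#Q'\,(\epsilon_1r)^s\le1$ for all such $s$. Let $s\to\delta$.
\end{proof}

\subsection{Cut sets}
A subset of a metric space is \emph{$r$-connected} if any two of its points are joined by a finite chain in the subset with steps of length at most $r$.

\begin{lemma}\label{cut}
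There are $L\ge1$ and finite sets $\Sigma_r\subset\Gamma$, for $0<r<1$, such that:
\begin{enumerate}
\item $r<c(\gamma)\le Lr$ for all $\gamma\in\Sigma_r$;
\item the set $X_r=\{p_\gamma\mid\gamma\in\Sigma_r\}$ is $Lr$-connected;
\item $X_r\to\Lambda$ in the Hausdorff distance as $r\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Cayley graph of a finite presentation, with edges given by right multiplication. The set $\{c>r\}$ is finite and contains the identity. Since $\Gamma$ is one-ended, its complement has a unique infinite component $\Omega_r$, and $\Gamma\setminus\Omega_r$ is finite. Let $D_r$ be the component of the identity in $\Gamma\setminus\Omega_r$, and let $\Sigma_r$ be the set of vertices of $D_r$ adjacent to $\Omega_r$. Such a vertex has $c>r$, since otherwise it would lie in $\Omega_r$. It also has a neighbour with $c\le r$. So (1) follows from \eqref{neighbour}.

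The set $D_r$ is connected. So is its complement, because every other component of $\Gamma\setminus\Omega_r$ is adjacent to $\Omega_r$. Call the set of edges leaving $D_r$ the cut. Suppose that the cut is divided into two nonempty classes and that no relator loop contains edges of both. Each relator loop crosses the cut an even number of times, so it crosses the first class an even number of times. Every loop is a sum of relator loops modulo two, so the same holds for every loop. But the two sides of the cut are connected, so some loop crosses each class exactly once. This is a contradiction. Hence any two vertices of $\Sigma_r$ are joined by a chain in $\Sigma_r$ whose steps have word length at most that of the longest relator. Now (2) follows from (1) and \eqref{neighbour}, after enlarging $L$.

By (1), every limit of points of $X_r$, as $r\to0$, lies in $\Lambda$. Conversely, take $\gamma_0$ as in Lemma~\ref{limitset}(3), with $p_{\gamma_0^n}\to p$, and let $h\in\Gamma$. Consider the path which goes from the identity to $h$ and then repeats a word for $\gamma_0$ forever. Along this path $p_\gamma\to hp$, by \eqref{neighbour}. The path meets $\Sigma_r$, and by (1) it does so later and later as $r\to0$. Thus $d(hp,X_r)\to0$. Since $\Gamma p$ is dense in the compact set $\Lambda$, this proves (3).
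\end{proof}

\subsection{Finite length}

\begin{definition}
A point $p\in\Lambda$ is \emph{radial} along a sequence $(\gamma_n)$ of distinct elements of $\Gamma$ if $d(p,p_{\gamma_n})/c(\gamma_n)$ is bounded.
\end{definition}

Let $\Hm$ denote the one-dimensional Hausdorff measure.

\begin{proposition}\label{length}
We have $\delta\ge1$. If $\delta=1$, then $\Lambda$ is a Lipschitz image of $[0,1]$, and it contains a set of radial points of positive $\Hm$-measure.
\end{proposition}

\begin{proof}
Let $N_r$ be a maximal $r$-separated subset of $X_r$. It is $(L+2)r$-connected and converges to $\Lambda$. The set $\Lambda$ spans $V$, so it has positive diameter. Together with Lemma~\ref{packing}, this gives a constant $C$ such that, for small $r$,
\[
C^{-1}r^{-1}\le\#N_r\le Cr^{-\delta}.
\]
Hence $\delta\ge1$.

Suppose that $\delta=1$. Going around a spanning tree of $N_r$ with edges of length at most $(L+2)r$ gives a curve whose length is bounded independently of $r$. Parametrize these curves by $[0,1]$ with constant speed. A subsequence converges uniformly to a Lipschitz curve with image $\Lambda$. In particular, $\Lambda$ is connected and $\Hm(\Lambda)<\infty$.

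Since $\Lambda$ spans $V$, inequality \eqref{attract} gives $C_1$ with $d(p_\gamma,\Lambda)\le C_1r$ for all $\gamma\in\Sigma_r$. Choose a $(2C_1+3)r$-separated subset of $N_r$ containing a definite proportion of its points. Near each of them choose a point of $\Lambda$ at distance at most $C_1r$. The balls of radius $r$ about these points are disjoint. Since $\Lambda$ is connected, each meets $\Lambda$ in measure at least $r$. So the sets
\[
\Lambda^r=\{p\in\Lambda\mid d(p,X_r)\le(C_1+1)r\}
\]
have measure bounded below, for small $r$. As $\Hm(\Lambda)<\infty$, the points which lie in $\Lambda^{1/n}$ for infinitely many $n$ form a set of positive measure. They are radial.
\end{proof}

\section{Rescaling and Monotone Forms}\label{sec4}

\subsection{Rescaling at a tangent}
Let $p$ be radial along $(\gamma_n)$. Pass to a subsequence such that $k_{\gamma_n}\to k$ and $l_{\gamma_n}\to l$. Put $\hat p=kv_0$ and $\psi=\lim\psi_{\gamma_n}$. We identify $w\in\hat p^\perp$ with $[\hat p+w]$. In this affine chart we may divide points and subsets of $\PP(V)$ by $r>0$.

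We say that a unit vector $t\in\hat p^\perp$ is \emph{tangent} to $\Lambda$ at $p$ if every limit of points $w_n\in\Lambda/r_n$, with $r_n\to0$, lies on the line $\R t$.

\begin{lemma}\label{rescale}
Suppose that $p$ is radial along $(\gamma_n)$ and that $t$ is tangent to $\Lambda$ at $p$. After passing to a subsequence, there is $\phi\in V^*$ such that:
\begin{enumerate}
\item the maps $\Phi_n(q)=(\gamma_nq)/c(\gamma_n)$ converge locally uniformly on $\PP(V)\setminus\ker\psi$ to $f(q)t$, where $f=\phi/\psi$;
\item $\dim\g_\alpha=1$, $\ \hat p\wedge t=\pm k\e$, and $\psi\wedge\phi=\pm\e^*\circ l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\gamma_n/\|\gamma_n\|=\hat p\otimes\psi_n+c(\gamma_n)T_n$, where $T_n$ takes values in $\hat p^\perp$. By \eqref{rankone}, $\psi_n\to\psi$. Since $p$ is radial, $T_n$ is bounded, so we may assume that $T_n\to T$. Then
\[
\Phi_n(q)=\frac{T_n\hat q}{\psi_n(\hat q)}\longrightarrow\frac{T\hat q}{\psi(\hat q)}
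\]
locally uniformly off $\ker\psi$. For $q\in\Lambda\setminus\ker\psi$ the limit lies on $\R t$. These points span $V$ by Lemma~\ref{limitset}, so $T=t\otimes\phi$ for some $\phi$. This proves (1).

Taking exterior squares gives $\bar\gamma_n\to(\hat p\wedge t)\otimes(\psi\wedge\phi)$. This limit is also $kAl$, with $A$ as in \eqref{KAL}. So $A$ has rank at most one. It follows that $\dim\g_{-\alpha}=1$ and that $A$ is the orthogonal projection onto $\R\e$. Comparing the two expressions proves (2).
\end{proof}

\subsection{The limit set is a circle}

\begin{proposition}\label{circle}
If $\delta=1$, then $\dim\g_\alpha=1$ and $\Lambda$ is a rectifiable Jordan curve. Moreover, the action on $\Lambda$ of a finite index subgroup of $\Gamma$ is faithful, and is topologically conjugate to the action of a torsion-free cocompact Fuchsian group on $\partial\D$.
\end{proposition}

\begin{proof}
The set $\Lambda$ is rectifiable and has finite length. So, at $\Hm$-almost every $p\in\Lambda$, there is a unit vector $t$ such that
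\begin{equation}\label{blowup}
\Hm|_{\Lambda/r}\longrightarrow\Hm|_{\R t}\quad\text{weakly as } r\to0
\end{equation}
(see \cite[Theorem~2.83]{AFP}). Since $\Lambda$ is connected, the mass of $\Lambda/r$ in a ball centred on it is bounded below in terms of the radius. Hence \eqref{blowup} implies that $t$ is tangent to $\Lambda$ at $p$. By Proposition~\ref{length} we can choose $p$ radial as well. Lemma~\ref{rescale} gives $\dim\g_\alpha=1$ and a function $f=\phi/\psi$, with $\phi$ and $\psi$ linearly independent.

\emph{Step 1: if $A_1,A_2\subset\Lambda\setminus\ker\psi$ are disjoint compact arcs, then $f(A_1)\cap f(A_2)$ has empty interior.} Otherwise its interior contains a compact interval $J$ of positive length. Consider the compact cylinder
\[
Z=\{w\in\hat p^\perp\mid\langle w,t\rangle\in J,\ \mathrm{dist}(w,\R t)\le1\}.
\]
For large $n$, the sets $\Phi_n(A_1)$ and $\Phi_n(A_2)$ are disjoint arcs in $\Lambda/c(\gamma_n)$. They lie within distance one of $\R t$, and their orthogonal projections to this line both cover $Jt$. So $\Lambda/c(\gamma_n)$ has measure at least $2|J|$ in $Z$. This contradicts \eqref{blowup}.

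\emph{Step 2: $\Lambda$ is a circle.} As a continuous image of $[0,1]$, the space $\Lambda$ is locally connected, and its connected open subsets are arcwise connected. By Lemma~\ref{limitset}(2), $f$ is not constant on any nonempty open subset of $\Lambda\setminus\ker\psi$. So every such subset contains an arc on which $f$ is not constant.

Choose one such arc $A$, write $f(A)=[a,b]$, and let
\[
O=\{q\in\Lambda\setminus\ker\psi\mid a<f(q)<b\}.
\]
If the open set $O\setminus A$ were nonempty, it would contain a second such arc, contradicting Step~1. Hence $O\subset A$, and some open subset of $\Lambda$ is homeomorphic to $\R$. By minimality, $\Lambda$ is a compact connected one-manifold. It is rectifiable because $\Hm(\Lambda)<\infty$.

\emph{Step 3: $\Gamma$ acts on $\Lambda$ as a convergence group.} Let $(h_n)$ be a sequence of distinct elements of $\Gamma$. After passing to a subsequence, $p_{h_n}\to q_0\in\Lambda$ and $\psi_{h_n}\to\psi'$. Then $h_nq\to q_0$ for all $q$ in the dense subset $\Lambda\setminus\ker\psi'$. Choose $q_1\in\Lambda\setminus\{q_0\}$, and assume that $h_n^{-1}q_1\to y$. Any compact subset of $\Lambda\setminus\{y\}$ lies in a compact arc $I\not\ni y$ whose endpoints are outside $\ker\psi'$. For large $n$ the arc $h_nI$ misses $q_1$, and its endpoints converge to $q_0$. So $h_nI\to q_0$, as required.

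By Selberg's lemma, some finite index subgroup is torsion-free and preserves the orientation of $\Lambda$. It acts faithfully, since the kernel of a convergence action is finite. By the convergence group theorem \cite{Tukia,Gabai,CJ}, its action is conjugate to that of a Fuchsian group. A finitely generated one-ended Fuchsian group is cocompact.
\end{proof}

When $\delta=1$, we now replace $\Gamma$ by this subgroup and orient $\Lambda$.

\subsection{Monotone forms}
For $\eta\in\wedge^2V^*$ and $q,q'\in\PP(V)$, write $\eta(q,q')=\eta(\hat q\wedge\hat q')$.

\begin{definition}
A nonzero decomposable form $\eta\in\wedge^2V^*$ is \emph{monotone} if
\begin{equation}\label{monotone}
\eta(q_1,q_2)\,\eta(q_2,q_3)\,\eta(q_1,q_3)\ge0
\end{equation}
for all positively ordered triples $(q_1,q_2,q_3)$ in $\Lambda$.
\end{definition}

The product does not depend on the choice of the vectors $\hat q_i$. The set of monotone forms is invariant under $\Gamma$ and under positive scalars.

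\begin{lemma}\label{order}
Let $\zeta$ be an orientation-preserving homeomorphism from an open interval onto an open arc of $\Lambda$. Suppose that $\zeta$ is differentiable at $0$ with nonzero derivative, and that $p=\zeta(0)$ is radial along $(\gamma_n)$. Then $t=\zeta'(0)/\|\zeta'(0)\|$ is tangent to $\Lambda$ at $p$, and the form $\psi\wedge\phi=\pm\e^*\circ l$ of Lemma~\ref{rescale} is monotone.
\end{lemma}

\begin{proof}
After rescaling the parameter, $\zeta(s)=st+o(s)$ in the chart. Points of $\Lambda$ close to $p$ have small parameter, so $t$ is tangent. For $q\in\Lambda\setminus\ker\psi$ and large $n$, write $\gamma_nq=\zeta(s_n(q))$. Then $s_n(q)/c(\gamma_n)\to f(q)$. The elements $\gamma_n$ preserve the cyclic order. So for a positively ordered triple in $\Lambda\setminus\ker\psi$,
\[
\big(f(q_2)-f(q_1)\big)\big(f(q_3)-f(q_2)\big)\big(f(q_3)-f(q_1)\big)\ge0.
\]
Multiplying by $\prod_i\psi(\hat q_i)^2$ gives \eqref{monotone} for this triple. The general case follows by density.
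\end{proof}

\section{Proof of Theorem~\ref{single}}\label{sec5}

In this section we identify $\Lambda$ equivariantly with $\partial\D=\R/2\pi\mathbb Z$, and write $|I|$ for the length of an arc in $\partial\D$. Fix $b_0\in\D$ at the centre of the disk.

Every arc of $\Lambda$ spans $V$, so the vectors $\hat q\wedge\hat q'$ with $q,q'$ in a given arc span $\wedge^2V$. By compactness, for each $\epsilon>0$ there is $\epsilon'>0$ such that
\begin{equation}\label{spanning}
\sup_{q,q'\in I}|\eta(q,q')|>\epsilon'\|\eta\|\qquad\text{whenever } |I|\ge\epsilon\text{ and } 0\ne\eta\in\wedge^2V^*.
\end{equation}

For $\gamma\in\Gamma$, let $I_\gamma$ be the arc of length one centred at the point opposite to the direction of $\gamma^{-1}b_0$. Then $\gamma I_\gamma$ lies in the shadow of a ball of bounded radius about $\gamma b_0$. In particular,
\begin{equation}\label{shadow}
|\gamma I_\gamma|\le Ce^{-d_\D(b_0,\gamma b_0)},
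\end{equation}
and for each $n$ the arcs $\gamma I_\gamma$ with $n\le d_\D(b_0,\gamma b_0)<n+1$ have overlap bounded independently of $n$.

\begin{lemma}\label{holder}
There are $\theta,C>0$ such that $|\eta(q,q')|\le C|I|^\theta$ for every monotone form $\eta$ of norm one, every arc $I$, and all $q,q'\in I$.
\end{lemma}

\begin{proof}
Write $\eta=\psi\wedge\phi$ with $\psi,\phi$ orthonormal, and let $f_\eta(q)=[\psi(\hat q):\phi(\hat q)]\in\R\mathrm P^1$. This map is defined and continuous on a dense open subset of $\Lambda$. It is not constant on any arc, so it takes infinitely many values on each arc.

By \eqref{monotone}, $f_\eta$ preserves the cyclic order of any three points with distinct images, for a suitable orientation of $\R\mathrm P^1$. It is also injective. Indeed, suppose that $f_\eta(q)=f_\eta(q')$ with $q\ne q'$. Choose $x,z$ such that $(q,x,q',z)$ is positively ordered and $q,x,z$ have distinct images. Then $(q,x,z)$ and $(x,q',z)$ give opposite orders on the same three points.

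Identify $\R\mathrm P^1$ with $\R/\pi\mathbb Z$, and consider the projectively invariant measure $\nu=ds\,ds'/\sin^2(s-s')$ on pairs of points. For $(q_1,q_2,q_3,q_4)$ positively ordered in the domain of $f_\eta$,
\begin{equation}\label{crossratio}
\nu\big([f_\eta q_2,f_\eta q_3]\times[f_\eta q_4,f_\eta q_1]\big)=\log\frac{|\eta(q_1,q_3)|\,|\eta(q_2,q_4)|}{|\eta(q_1,q_2)|\,|\eta(q_3,q_4)|}.
\end{equation}

For $x\in\R/2\pi\mathbb Z$ and $j\ge1$, let
\[
J_j^+=(x+2^{-j},\,x+2^{1-j}),\qquad J_j^-=(x-2^{1-j},\,x-2^{-j}).
\]
Since $\Gamma$ is cocompact, there is $\epsilon\in(0,1)$, independent of $x$ and $j$, such that both arcs $\gamma^{-1}J_j^\pm$ have length at least $\epsilon$ for some $\gamma\in\Gamma$. Let $\epsilon'$ be as in \eqref{spanning}, and let $\eta'$ be the monotone form $\eta\circ\gamma/\|\eta\circ\gamma\|$. The angle between $f_{\eta'}(q)$ and $f_{\eta'}(q')$ is at least $|\eta'(q,q')|$. So each of the arcs $\gamma^{-1}J_j^\pm$ contains two points whose images under $f_{\eta'}$ bound an interval of length at least $\epsilon'$. The product of these two intervals has $\nu$-measure at least $\epsilon'^2$.

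Now $f_\eta\circ\gamma$ and $f_{\eta'}$ differ by a projective transformation. Hence there are subarcs of $J_j^+$ and $J_j^-$ whose endpoints are sent by $f_\eta$ to the sides of a box of $\nu$-measure at least $\epsilon'^2$.

Let $q_1<q_2$ be points of $(x-2^{-n},x+2^{-n})$ with $\eta(q_1,q_2)\ne0$. Choose $q_3<q_4$ in $(x+2,x+3)$ with $|\eta(q_3,q_4)|\ge\epsilon'$. Since $f_\eta$ is injective and preserves the cyclic order, the boxes found above for $j=1,\dots,n$ are disjoint and lie in the box of \eqref{crossratio}. The numerator in \eqref{crossratio} is at most one. Therefore
\[
|\eta(q_1,q_2)|\le\frac1{\epsilon'}\,e^{-n\epsilon'^2},
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{single}]
The inequality $\delta\ge1$ is Proposition~\ref{length}. Suppose that $\delta=1$. By Proposition~\ref{circle}, it remains to prove that $\Gamma$ is $\alpha$-Anosov.

The arclength parametrization of $\Lambda$ is differentiable with nonzero derivative almost everywhere. By Proposition~\ref{length}, one such point is radial. So Lemma~\ref{order} provides a monotone form $\pm\e^*\circ l$, with $l\in K$.

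Let $\eta$ be any monotone form of norm one, and let $\gamma\in\Gamma$. For $q,q'\in I_\gamma$, Lemma~\ref{holder} and \eqref{shadow} give
\[
|(\eta\circ\gamma)(q,q')|\le\|\gamma\|^2\,|\eta(\gamma q,\gamma q')|\le C\|\gamma\|^2e^{-\theta d_\D(b_0,\gamma b_0)}.
\]
By \eqref{spanning}, after enlarging $C$,
\begin{equation}\label{decay}
\|\eta\circ\gamma\|\le C\|\gamma\|^2e^{-\theta d_\D(b_0,\gamma b_0)}.
\end{equation}
The span of the monotone forms is $\Gamma$-invariant, hence $G$-invariant. It therefore contains the forms $\e^*\circ k^{-1}$, $k\in K$. These are bounded linear combinations of finitely many monotone forms, so they satisfy \eqref{decay} with a larger constant. Take $k=k_\gamma$. Since
\[
\|\e^*\circ k_\gamma^{-1}\circ\gamma\|=\sigma_1(\gamma)\sigma_2(\gamma)=c(\gamma)\|\gamma\|^2,
\]
we obtain $c(\gamma)\le Ce^{-\theta d_\D(b_0,\gamma b_0)}$. Thus $\Gamma$ is $\alpha$-Anosov.

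Conversely, let $\Gamma$ be an $\alpha$-Anosov closed surface group with rectifiable limit curve. Identify $\Lambda$ with $\partial\D$ by the limit map. Inequality \eqref{spanning} still holds, and it gives $q,q'\in I_\gamma$ with
\[
d(\gamma q,\gamma q')\ge\frac{\|\gamma\hat q\wedge\gamma\hat q'\|}{\|\gamma\|^2}\ge\epsilon'c(\gamma).
\]
So the arc $\gamma I_\gamma$ of $\Lambda$ has $\Hm$-measure at least $\epsilon'c(\gamma)$. By bounded overlap, the sum of $c(\gamma)$ over $n\le d_\D(b_0,\gamma b_0)<n+1$ is bounded independently of $n$. As $c(\gamma)$ decays exponentially in $n$, the series $\sum c(\gamma)^s$ converges for all $s>1$.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{hitchin}}\label{sec6}

\subsection{The velocity of the limit curve}
Suppose that $G$ has a $\Theta$-positive structure, that $\Gamma$ is as in Theorem~\ref{main}, and that $\delta_\Gamma(\alpha)=1$ for all $\alpha\in\Theta$. By Theorem~\ref{single}, $\Gamma$ is $\Theta$-Anosov and is virtually a closed surface group. The limit map does not change when we pass to a finite index subgroup, so we may regard $\Gamma$ as a cocompact Fuchsian group with limit map $\xi:\partial\D\to\mathcal F_\Theta$.

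Each $\xi_\alpha$ is a rectifiable path, and $\mathcal F_\Theta$ embeds in $\prod_{\alpha\in\Theta}\PP(V_\alpha)$. So $\xi$ is rectifiable, and we parametrize it by arclength.

A \emph{chart} is a pair $(g,y)\in G\times\partial\D$ with $gF_\infty=\xi(y)$. It determines a locally Lipschitz map $u:\partial\D\setminus\{y\}\to\U$ by $\xi(x)=g\,u(x)F_0$. We order $\partial\D\setminus\{y\}$ by the orientation.

\begin{proposition}\label{velocity}
For each chart there is a choice of the cones such that $u(x)^{-1}u(x')\in\U^{>0}$ whenever $x<x'$.
\end{proposition}

\begin{proof}
At a point $x\ne y$ where $\xi$ is differentiable, let $Y(x)=u(x)^{-1}\dot u(x)$. For $\alpha\in\Theta$, let $Y^\alpha(x)$ be the sum of those root components of $Y(x)$ whose roots involve $\alpha$. We fix $\alpha$ and work in $V=V_\alpha$. The lift $w=g\,u\,v_0$ of $\xi_\alpha$ satisfies
\begin{equation}\label{tangent}
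\tau:=w\wedge\dot w=g\,u\,(v_0\wedge Y^\alpha v_0).
\end{equation}
Changing the chart multiplies $\tau(x)$ by a positive number.

We know that $\dim\g_{-\alpha}=1$. For $H$ in the open chamber, the maps $e^{s\alpha(H)}\mathrm{Ad}(e^{sH})$ converge on $\mathfrak u_{-\alpha}$, as $s\to+\infty$, to the projection onto $\g_{-\alpha}$. So this projection maps $\cone_\alpha$ onto a half-line contained in $\cone_\alpha$. Choose the sign of $\cone_\alpha$ so that this half-line contains $Y_\alpha$, and put
\[
\mathcal C=\R_{>0}\,\mathsf L_\Theta^\circ\,\e\ \subset\ \{v_0\wedge Xv_0\mid X\in\cone_\alpha\setminus\{0\}\}.
\]
Then $\mathcal C\cap-\mathcal C=\emptyset$, and $\e^*\ge0$ on $\mathcal C$. The identity component of $\mathsf P_\Theta$ preserves $\mathcal C$, and $M\e\subset\{\pm\e\}$. Hence each connected component of $\mathsf P_\Theta$ either preserves $\mathcal C$ or maps it onto $-\mathcal C$.

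\emph{Step 1: if $Y^\alpha(x)\ne0$, then $v_0\wedge Y^\alpha(x)v_0\in\pm\mathcal C$.} Let $\gamma_nb_0\to x$ at bounded distance from a geodesic ray. After passing to a subsequence, $\gamma_n^{-1}b_0\to y_0$ and $\gamma_n^{-1}x\to x_0\ne y_0$, while $k_{\gamma_n}\to k$ and $l_{\gamma_n}\to l$. By \eqref{cartan} and transversality, the form $\psi=\lim\psi_{\gamma_n}$ does not vanish on $\xi_\alpha(x_0)$. Applying \eqref{attract} to the points $\xi_\alpha(\gamma_n^{-1}x)$, we see that $\xi_\alpha(x)$ is radial along $(\gamma_n)$.

By Lemmas~\ref{order} and~\ref{rescale}, $\tau(x)\in\R k\e$. Since $kF_0=\xi(x)=g\,u(x)F_0$, we have $(g\,u(x))^{-1}k\in\mathsf P_\Theta$. The claim now follows from \eqref{tangent}.

The same lemmas give a monotone form $\pm\e^*\circ l$, where $(l^{-1},y_0)$ is a chart. We fix one such form for the next step.

\emph{Step 2: the sign in Step 1 does not depend on $x$.} Let $x_1<x_2$ be two points at which $Y^\alpha$ is defined and nonzero. Each $\tau(x_i)$ is a nonzero vector in $\R K\e$. So the conditions $\e^*(lh^{-1}\tau(x_i))\ne0$ define nonempty Zariski open sets of elements $h\in G$. By Lemma~\ref{limitset}(1), some $h\in\Gamma$ satisfies both conditions and has $hy_0\notin[x_1,x_2]$.

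Put $g'=hl^{-1}$. Then $(g',hy_0)$ is a chart, and we denote its data by $u'$, $Y'$ and $\tau'$. The form $\eta=\pm\e^*\circ g'^{-1}$ is monotone. Letting $q_2$ tend to $q_1$ from the right in \eqref{monotone} shows that $\eta(\tau')\ge0$ wherever $\tau'$ is defined. Since $\e^*$ is $\U$-invariant, \eqref{tangent} gives
\[
\eta(\tau')=\pm\,\e^*(v_0\wedge Y'^\alpha v_0),
\]
with a sign that does not depend on the point. By the choice of $h$, this is nonzero at $x_1$ and $x_2$. Hence, by Step~1, the two vectors $v_0\wedge Y'^\alpha(x_i)v_0$ lie both in $\mathcal C$ or both in $-\mathcal C$.

Finally, $b=(gu)^{-1}g'u'$ is a continuous map from $[x_1,x_2]$ to $\mathsf P_\Theta$, so it stays in one component. By \eqref{tangent}, $v_0\wedge Y^\alpha v_0$ is a positive multiple of $b\,(v_0\wedge Y'^\alpha v_0)$. So the signs at $x_1$ and $x_2$ also agree in the original chart.

\emph{Step 3.} After replacing some of the cones by their opposites, we have $Y^\alpha\in\cone_\alpha\subset\mathfrak u_{-\alpha}$ almost everywhere, for all $\alpha\in\Theta$. Every root of the Lie algebra of $\U$ involves some $\alpha\in\Theta$. So $Y=\sum_\alpha Y^\alpha\in\bigoplus_\alpha\cone_\alpha$. The proposition follows from Lemma~\ref{integrate}, the transversality of $\xi$, and \eqref{strict}.
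\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The inequality is part of Theorem~\ref{single}. Suppose that equality holds for all $\alpha\in\Theta$. Given a cyclically ordered tuple, apply Proposition~\ref{velocity} in a chart based at its last point. This shows that $\xi$ is positive.

The converse is \cite[Theorem~1.2]{Y1}; we include a short argument. Let $\Gamma$ be $\Theta$-positive. Then it is $\Theta$-Anosov, and the positive map is its limit map \cite{GLW}. Let $\pi:\U\to\bigoplus_\alpha\mathfrak u_{-\alpha}$ be the homomorphism given by the corresponding components of the logarithm. Fix a left-invariant Riemannian metric on $\U$.

The cone $\bigoplus\cone_\alpha$ contains no line, so $\sum\|X_i\|\le C\|\sum X_i\|$ for any finite family of its elements. Hence $d(1,v)\le C\|\pi(v)\|$ for all $v\in\U^{\ge0}$. Fix a chart, and let $x_1<\dots<x_m$. By positivity, all the elements $u(x_i)^{-1}u(x_{i+1})$ lie in $\U^{\ge0}$ for a single choice of the cones. Therefore
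\[
\sum_i d(u(x_i),u(x_{i+1}))\le C^2\,\|\pi(u(x_1)^{-1}u(x_m))\|.
\]
So $\xi$ is rectifiable, and Theorem~\ref{single} gives $\delta_\Gamma(\alpha)=1$ for all $\alpha\in\Theta$.
\end{proof}

\subsection{The Hitchin case}

\begin{proof}[Proof of Theorem~\ref{hitchin}]
A Hitchin representation has exponent one for every simple root \cite{PS,PSW1}. This gives one direction.

Suppose that $\delta_\Gamma(\alpha_k)\le1$ for all $k$. Let $H$ be the identity component of the real Zariski closure of $\Gamma$, and put $\Gamma_0=\Gamma\cap H$. The group $H$ is reductive. After conjugation, it is stable under taking adjoints \cite{Mostow} and has a Cartan subspace $\mathfrak a_H$ consisting of real diagonal matrices. Let $\kappa_H$ be its Cartan projection, and $\Delta_H$ its set of simple restricted roots.

\emph{Step 1: the chambers are compatible.} The vector $\kappa(\gamma)$ is obtained from $\kappa_H(\gamma)$ by permuting coordinates. All the exponents are finite, so the distance from $\kappa_H(\gamma)$ to the walls of $\mathrm{PSL}(d,\C)$ tends to infinity with $\gamma$. Adjacent vertices of a Cayley graph of $\Gamma_0$ have Cartan projections at bounded distance. As $\Gamma_0$ is one-ended, all but finitely many of the $\kappa_H(\gamma)$ lie in a single open chamber. After conjugating by a permutation matrix,
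\[
\kappa(\gamma)=\kappa_H(\gamma)\qquad\text{for all but finitely many }\gamma\in\Gamma_0.
\]
In particular, the centralizer of $\mathfrak a_H$ is diagonal, and a root of $\mathrm{PSL}(d,\C)$ which restricts to a positive root of $H$ is positive.

\emph{Step 2: simple roots of $H$ come from simple roots.} Each $\beta\in\Delta_H$ is the restriction of a positive root, so $\delta_{\Gamma_0}(\beta)\le1$. Let $H'$ be the quotient of $H$ by its centre and its compact factors. If $\Delta_H\ne\emptyset$, the projection $\Gamma_0\to H'$ therefore has finite kernel, and its image is Zariski dense. By Theorem~\ref{single}, $\delta_{\Gamma_0}(\beta)=1$ and the root space $\mathfrak h_{-\beta}$ is a real line.

If $\beta$ were the restriction of a sum of two or more simple roots, the Cauchy--Schwarz inequality would give $\delta_{\Gamma_0}(\beta)\le\frac12$. So every root which restricts to $\beta$ is simple. It follows that $\mathfrak h_{-\beta}$ is spanned by a matrix
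\[
X_\beta=\sum_{k\in I_\beta}z_kE_{k+1,k},\qquad z_k\in\C^*,
\]
where the sets $I_\beta\subset\{1,\dots,d-1\}$ are pairwise disjoint.

\emph{Step 3: the sets $I_\beta$ cover $\{1,\dots,d-1\}$.} The Lie algebra of $H$ is generated by diagonal matrices, the $X_\beta$, and their adjoints. If $k$ lies in no $I_\beta$, then every $h\in H$ is block diagonal, with blocks $h_1,h_2$ of sizes $k$ and $d-k$. Consider the homomorphism
\[
\chi(h)=\tfrac1k\log|\det h_1|-\tfrac1{d-k}\log|\det h_2|.
\]
For all but finitely many $\gamma\in\Gamma_0$, we have $\chi(\gamma)=\chi(\exp\kappa_H(\gamma))\ge\alpha_k(\kappa(\gamma))>0$. This is impossible, since $\chi(\gamma^{-1})=-\chi(\gamma)$.

So every $\alpha_k$ restricts to a simple root of $H$. By Theorem~\ref{single}, $\Gamma_0$ is virtually a closed surface group and is Anosov for every $\alpha_k$. The same then holds for $\Gamma$. Its limit map $\xi$ to the manifold of complete flags of $\C^d$ is the composition of the limit map in $\mathcal F_{\Delta_H}$ with the orbit map $hF_0^H\mapsto hF_0$. Here $F_0^H,F_\infty^H$ and $F_0,F_\infty$ denote the standard pairs of flags for $H$ and for $\C^d$. The orbit map sends $F_\infty^H$ to $F_\infty$, because $F_\infty$ is the only flag fixed by $\exp\sum_\beta X_\beta$.

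\emph{Step 4: positivity.} The half-lines in the $\mathfrak h_{-\beta}$ define a $\Delta_H$-positive structure on $H'$. Apply Proposition~\ref{velocity} in one chart, and choose the sign of each $X_\beta$ so that it lies in the resulting cone. Conjugate by a diagonal matrix so that all $z_k=1$.

Each $\exp(sX_\beta)$, $s\ge0$, is then a real totally nonnegative matrix. So there are $g\in\mathrm{PSL}(d,\C)$ and $y\in\partial\Gamma$ such that
\[
\xi(y)=gF_\infty,\qquad \xi(x)=g\,u(x)F_0\quad\text{for } x\ne y,
\]
where $u(x)^{-1}u(x')$ is real, lower unitriangular and totally nonnegative whenever $x<x'$. By transversality and \eqref{strict}, these matrices lie in the positive semigroup of $\mathrm{PSL}(d,\R)$. Fix $x_0\ne y$ and conjugate $\Gamma$ by $(g\,u(x_0))^{-1}$. Then $\xi$ takes values in the real flag manifold. It is positive, because every cyclically ordered tuple is a subtuple of one containing $y$.

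Finally, each $\gamma\in\Gamma$ agrees with its complex conjugate on the image of $\xi$. That image contains a triple $(F_0,vF_0,F_\infty)$ with $v\in\U^{>0}$. An element fixing this triple is diagonal and commutes with $v$. It is trivial, since the subdiagonal entries of $v$ are nonzero. Hence $\Gamma\subset\mathrm{PGL}(d,\R)$.
\end{proof}

\end{document}
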